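\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\ddc}{\sqrt{-1}\partial\bar\partial}
\newcommand{\Ca}{\mathcal C}
\newcommand{\DF}{\operatorname{DF}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\title{Canonical limits of the Calabi flow on K\"ahler surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We consider the Calabi flow with bounded Sobolev constants in an arbitrary
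K\"ahler class on an arbitrary compact K\"ahler surface. The flow converges,
without loss of Calabi energy, to an extremal orbifold that depends only on
the surface and the class. In nonnegative Kodaira dimension the limit is a
constant scalar curvature metric on the original surface. In negative Kodaira
dimension it is reached by two degenerations, the first of which attains
Donaldson's lower bound for the Calabi functional. This removes the
polarization and both numerical hypotheses from a theorem of Li, Wang and
Zheng. We also exhibit Calabi flows on the quintic del Pezzo surface whose
limit is singular.
\end{abstract}

{\small\tableofcontents}

\section{Introduction}

Let $M$ be a compact connected K\"ahler surface with a K\"ahler class
$\Omega$. Our normalization of the Calabi flow is
\begin{equation}
[\omega(t)]=2\pi\Omega,\qquad \omega(t)=\omega(0)+\ddc\varphi(t),\qquad
\partial_t\varphi=S-\bar S.
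\end{equation}
Here $S$ is the complex scalar curvature, and $\bar S$ is its mean for
$dV_t=\omega(t)^2/2$. The total volume is denoted by $V$. The Calabi energy is
$\Ca(\omega)=\int(S-\bar S)^2dV$, and $\Ca(t)=\Ca(\omega(t))$.
We make a single assumption, the \emph{Sobolev bound}
\begin{equation}\label{sob}
\|u\|_{4}^2\leq C_S\bigl(\|\nabla u\|_{2}^2+V^{-1/2}\|u\|_{2}^2\bigr)
\qquad\text{for all }u,\text{ with $C_S$ independent of $t$}.
\end{equation}
By work of Li, Wang and Zheng, such a flow exists for all time \cite{LWZ1}
and subconverges to extremal K\"ahler orbifolds \cite{LWZ2}. We call these
orbifolds its \emph{geometric limits}.

The same authors identified the limit in two situations. In
\cite[Theorem 1.1]{LWZ3} they assume
\begin{equation}\label{num}
\Omega=c_1(L),\qquad \chi(\OO_M)=1,\qquad c_1(M)\cdot\Omega>0.
\end{equation}
They prove a uniform Bergman estimate, show that a fixed flow has only one
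limit, and realize that limit by a test configuration. In \cite{LWZ4} they
treat real classes in the controlled cone, with initial energy below an
explicit threshold, and show that there the limit does not depend on the
initial metric. Both settings force $M$ to be rational and $\bar S$ to be
positive. Neither paper asserts that the degeneration is optimal, and
\cite[Section 6]{LWZ3} leaves open whether a singular limit can occur.

We remove all of these restrictions and settle both points. A
\emph{degeneration} is a test configuration in which the weights and the
polarization may be real. Subsection~\ref{sec:deg} defines it, together with
its Donaldson--Futaki invariant $\DF$ and its norm. We write cscK for constant
scalar curvature K\"ahler, and $\kappa(M)$ for the Kodaira dimension.

\begin{theorem}[The limit of the flow]\label{main}
Let $M$ be any compact connected K\"ahler surface and $\Omega$ any K\"ahler
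class. Let $\omega(t)$ be a Calabi flow in $2\pi\Omega$ satisfying
\eqref{sob}.
\begin{enumerate}[font=\normalfont\bfseries]
\item \textbf{\upshape Uniqueness.} All geometric limits are holomorphically
isometric to one extremal orbifold $(Z,\omega_Z)$. Every other flow in
$2\pi\Omega$ satisfying \eqref{sob} has the same limit.

\item \textbf{\upshape Energy.} We have
$\lim_{t\to\infty}\Ca(t)=\Ca(\omega_Z)=\inf_{\omega\in2\pi\Omega}\Ca(\omega)$.

\item \textbf{\upshape Nonnegative Kodaira dimension.} If $\kappa(M)\geq0$,
then $\osc\varphi(t)$ is uniformly bounded, $2\pi\Omega$ contains a cscK
metric, and $(Z,\omega_Z)$ is $M$ with that metric.

\item \textbf{\upshape Optimal degeneration.} If $\kappa(M)=-\infty$, the flow
determines a degeneration $\Lambda$ of $(M,\Omega)$ with normal central fibre
$\overline M$, and $Z$ is the central fibre of a $\Lambda$-equivariant test
configuration for $\overline M$. If $\omega_Z$ is cscK, then $\Lambda=0$.
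Otherwise
\begin{equation}\label{opt}
\inf_{\omega\in2\pi\Omega}\Ca(\omega)^{1/2}
=\max_{\|\xi\|\neq0}\frac{-4\pi\DF(\xi)}{\|\xi\|}
=\frac{-4\pi\DF(\Lambda)}{\|\Lambda\|},
\end{equation}
where $\xi$ runs over all degenerations of $(M,\Omega)$. Any two flows
satisfying \eqref{sob} determine the same $\Lambda$. If $\Omega$ is rational,
a positive multiple of $\Lambda$ is an ordinary test configuration.

\item \textbf{\upshape Stability and existence.} If $\kappa(M)=-\infty$, then
$Z$ is the central fibre of a normal test configuration for $(M,\Omega)$, with
$\DF=0$ if $\omega_Z$ is cscK and $\DF<0$ otherwise. Hence K-semistability
makes $\omega_Z$ cscK, and K-polystability makes it a smooth cscK metric on
$M$ in $2\pi\Omega$. If $2\pi\Omega$ contains an extremal metric, then
$(Z,\omega_Z)$ is $M$ with that metric.

\item \textbf{\upshape Bergman estimate.} If $\Omega=c_1(L)$, there are $r$
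and $0<b\leq B$ such that the Bergman function $\rho_{r,t}$ of $L^r$ at time
$t$ satisfies $b\leq\rho_{r,t}\leq B$ for all $t\geq0$.
\end{enumerate}
\end{theorem}

Condition \eqref{num} implies $\kappa(M)=-\infty$. In that case our isometries
also preserve the limiting line bundles, so the theorem contains
\cite[Theorem 1.1]{LWZ3}. Orbifolds cannot be dispensed with in its
conclusion.

\begin{theorem}[A singular limit]\label{example}
The del Pezzo surface of degree five has a rational K\"ahler class containing
Calabi flows that satisfy \eqref{sob}, all of which converge to a singular
extremal orbifold.
\end{theorem}

In nonnegative Kodaira dimension we can also say exactly when the remaining
hypothesis holds for a global flow.

\begin{corollary}\label{cor}
If $\kappa(M)\geq0$, a global smooth Calabi flow satisfies \eqref{sob} if and
only if its class contains a cscK metric.
\end{corollary}

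Necessity is part (3). Sufficiency comes from a theorem of Li--Wang
\cite[Theorem 1.5]{LW}. Thus \eqref{sob} fails for every flow in Ross's
unstable classes on surfaces of general type \cite{Ross}. It also fails in
Sz\'ekelyhidi's ruled examples \cite{Sz}, where the flow does not converge to
a compact orbifold, so it cannot simply be dropped from Theorem~\ref{main}.
When $\kappa(M)=-\infty$, we do not decide whether its validity for global
flows depends only on the class.

The inequality underlying \eqref{opt} is due to Donaldson \cite{Don05}.
Xia \cite{Xia} proved a version with equality for finite-energy geodesic
rays. Hisamoto \cite{His} recently proved equality with the supremum over
test configurations for polarized manifolds. Part (4) adds that the supremum
is attained, by a degeneration with normal central fibre which the flow
selects. Its model is the work of Chen--Sun--Wang \cite[Section 4]{CSW} on
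flows with bounded curvature and diameter.

The proof has three new ingredients. First, comparing the decrease of the
K-energy with the Mabuchi distance travelled shows that no Calabi energy
escapes into the singular points. Second, when $\kappa(M)\geq0$, this fact and
a pluricanonical form bound the entropy, and then the potential. The identity
maps of $M$ then converge to an isomorphism $M\to Z$, without any projective
embedding. Third, when $\kappa(M)=-\infty$, the equality $b^+(M)=1$ and the
hard Lefschetz theorem give $\chi(\OO_Z)=\chi(\OO_M)$. This replaces the
numerical conditions in \eqref{num}. For polarized cscK sequences, invariance
of the Hilbert polynomial was proved earlier by Zhang--Zhou \cite{ZZ}, using
an analysis of the bubbles.

From that point we follow the finite-dimensional scheme of \cite{CSW,LWZ3}.
The following devices for real classes appear in \cite{LWZ4}: auxiliary
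bundles with harmonic curvature, their uniform ampleness, countability of the
spectra, and the comparison of Gram matrices for two flows. We include proofs
in the generality needed here.

Section~\ref{sec:pre} collects the background.
Section~\ref{sec:energy} treats the energy and the case $\kappa(M)\geq0$.
Sections~\ref{sec:pol} and \ref{sec:conv} treat the case $\kappa(M)=-\infty$.
Section~\ref{sec:ex} proves Theorem~\ref{example}.

\section{Preliminaries}\label{sec:pre}

We write $\Delta=\operatorname{tr}_\omega\ddc$, and $\bar v$ for the mean of
$v$. The Mabuchi $L^2$ distance $d_2$ and the K-energy $\mathcal M$ are both
defined using $dV$. Constants may depend on the flow, but not on $t$.

\subsection{Geometric compactness}

We use the compactness theorem of \cite{LWZ2} in the form recorded in
\cite[Theorem 2.1 and Lemma 2.3]{LWZ3}. It holds in every K\"ahler class.

\begin{theorem}[Li--Wang--Zheng]\label{compact}
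Assume \eqref{sob}. Every sequence $t_j\to\infty$ has a subsequence for which
the following data exist.
\begin{enumerate}[label=\textup{(\alph*)}]
\item A compact connected extremal K\"ahler orbifold $(Z,\omega_Z)$, of volume
$V$ and mean scalar curvature $\bar S$, and a finite set $\Sigma$ containing
its singular points. The local groups act freely on $S^3$.
\item Embeddings $\Phi_j$ into $M$ of an exhaustion of
$Z^\circ=Z\setminus\Sigma$, such that
\[
\Phi_j^*J\to J_Z,\qquad \Phi_j^*\omega(t_j+\tau)\to F_\tau^*\omega_Z,\qquad
F_\tau=\exp(\tfrac\tau2\nabla S_Z),
\]
smoothly on compact subsets of $Z^\circ\times\R$.
\item Gromov--Hausdorff approximations $\pi_j:(M,\omega(t_j))\to Z$, with
errors tending to zero and $\pi_j\Phi_j\to\mathrm{id}$. For each compact
$Q\subset Z^\circ$ there is a compact $Q'\subset Z^\circ$ with
$\pi_j^{-1}(Q)\subset\Phi_j(Q')$ for large $j$.
\end{enumerate}
\end{theorem}

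We allow $\Sigma$ to contain smooth points. Since the volumes agree,
$M\setminus\Phi_j(Q)$ has small volume when $Q$ and $j$ are large. The
Sobolev bound controls volume ratios, and hence the orders of the local groups
\cite[proof of Lemma 3.3]{LWZ3}. Fix an integer $D=D(C_S)$ divisible by all of
these orders.

\begin{lemma}[Potential estimates]\label{pot}
The following hold uniformly along the flow.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $v\geq0$ and $\Delta v\geq-av$, then $\sup v\leq C(a)\|v\|_1$.
If $\Delta v\geq-2$, then $\sup v\leq C(1+\|v_+\|_1)$.
\item If $\Delta v$ is a finite measure, then
$\|v-\bar v\|_1\leq C\|\Delta v\|_1$.
\item If the metrics of two potentials $\varphi,\psi$ satisfy \eqref{sob},
then $\|\varphi-\psi\|_\infty\leq C(1+d_2(\varphi,\psi))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is Moser iteration.

For (b), we first bound the first eigenvalue from below. If it tended to zero
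along $t_j$, the normalized eigenfunctions would be bounded in $L^4$. They
would therefore lose no $L^2$ mass outside large compact subsets of $Z^\circ$.
Their limit on the connected set $Z^\circ$ would be a constant of mean zero
and norm one, which is absurd. Hence, for $|g|\leq1$, the mean-zero solution
of $\Delta w=g-\bar g$ is bounded in $L^2$, and then in $L^\infty$ by (a).
Now use $\int(v-\bar v)g=\int w\,\Delta v$.

For (c), as in \cite[Section 3.1]{LWZ1}, apply (a) to $\psi-\varphi$ in the
metric of $\varphi$, and to $\varphi-\psi$ in the metric of $\psi$. Both $L^2$
norms are at most $Cd_2(\varphi,\psi)$ by \cite[Theorem 3]{Darvas}.
\end{proof}

\subsection{Degenerations and their invariants}\label{sec:deg}

Suppose that $L_1,\dots,L_p$ are very ample line bundles with
\begin{equation}\label{decomp}
\Omega=\sum_i\alpha_ic_1(L_i),\qquad \alpha_i>0.
\end{equation}
Bases of the spaces $H^0(M,L_i)$ embed $M$ in $\PP=\prod\PP^{N_i-1}$. Put
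$G=\prod SL(N_i,\C)$ and $K=\prod SU(N_i)$. The Hilbert scheme containing
$[M]$ embeds equivariantly in $\PP(E)$, for some representation $E$ of $G$.

A \emph{degeneration} consists of such an embedding of $M$ and an element
$\xi\in\operatorname{Lie}G$ that is diagonalizable with real eigenvalues. Its
central fibre is $\lim_{s\to\infty}e^{s\xi}[M]$. We identify degenerations
that induce the same weight filtrations on the spaces $H^0(M,L_i)$.

Let $T_\xi$ be the smallest algebraic torus whose Lie algebra contains $\xi$.
Distinct characters of $T_\xi$ take distinct values on $\xi$. So the central
fibre is $T_\xi$-invariant, and it does not change when $\xi$ moves slightly
in the real span of the cocharacters of $T_\xi$. If the eigenvalues of $\xi$
are integers, we have a test configuration polarized by
$\sum\alpha_i\OO_i(1)$. For irrational $\Omega$ it is a test configuration in
the sense of \cite{DR,SD}.

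Let $X\subset\PP$ be a $T_\xi$-invariant two-dimensional subscheme, and let
$\xi$ act on sections by pullback. For $k\in\Z^p$ with large entries, the
traces of $1,\xi,\xi^2$ on $H^0(X,\OO(k))$ are polynomials in $k$. They are
constant in connected flat families of invariant subschemes, and have rational
coefficients when $\xi$ is integral. Substitute $k=m\alpha$ and write them as
\[
a_0m^2+a_1m+\cdots,\qquad b_0m^3+b_1m^2+\cdots,\qquad c_0m^4+\cdots.
\]
Define
\[
\DF_X(\xi)=\frac{a_1b_0}{a_0}-b_1,\qquad \|\xi\|_X^2=c_0-\frac{b_0^2}{a_0}.
\]
The invariants of a degeneration are those of its central fibre.
K-semistability asks that $\DF\geq0$ for normal test configurations.
K-polystability asks in addition that equality hold only for products.

We need two standard formulas. Suppose that $X$ is an orbifold with isolated
singularities, with a K\"ahler form $\omega\in2\pi\sum\alpha_ic_1(\OO_i(1))$
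invariant under $e^{\sqrt{-1}\R\xi}$. Define $f_\xi$, of mean zero, by
$\frac{d}{ds}|_{0}(e^{s\xi})^*\omega=\ddc f_\xi$. Then
\begin{equation}\label{futaki}
\DF_X(\xi)=-\frac1{16\pi^2}\int_Xf_\xi(S-\bar S)\,dV,\qquad
\|\xi\|_X^2=\frac1{16\pi^2}\int_Xf_\xi^2\,dV.
\end{equation}
Also, for every degeneration of $(M,\Omega)$ and every $\omega\in2\pi\Omega$,
\begin{equation}\label{don}
-4\pi\DF(\xi)\leq\Ca(\omega)^{1/2}\|\xi\|.
\end{equation}
For integral $\alpha$ and $\xi$, formula \eqref{futaki} is equivariant
orbifold Riemann--Roch \cite[proof of Lemma 4.2]{LWZ3}, and \eqref{don} is
Donaldson's theorem \cite{Don05}. The rational case follows by homogeneity.
For the real case, approximate $\xi$ by rational elements of its torus,
$\alpha$ by rational $\alpha'$, and $\omega$ by
$\omega+\sum(\alpha_i'-\alpha_i)\omega_{\mathrm{FS},i}$. In \eqref{futaki} we
take the Fubini--Study forms invariant. All terms vary continuously.

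\subsection{Extremal uniqueness on a fixed orbifold}

A holomorphic vector field on a projective orbifold has a complex holomorphy
potential exactly when it lifts to an ample line bundle. It then lifts to
every line bundle. This is standard; see \cite{LS} for the smooth case.

\begin{theorem}\label{fixed}
Let $Z$ be a projective orbifold with isolated singularities. Let
$\omega_0,\omega_1$ be cohomologous extremal metrics with the same extremal
field $Y$. Let $R$ be the connected group generated by the holomorphic fields
that have potentials and commute with $Y$. Then $R$ is the complexification of
the connected group of Hamiltonian isometries of either metric, and
$a^*\omega_1=\omega_0$ for some $a\in R$.
\end{theorem}

\begin{proof}
This is the theorem of Berman--Berndtsson \cite{BB}. It is adapted to
orbifolds with $q(Z)=0$ in \cite[Theorem 2.5]{LWZ3}, and to real classes in
\cite[Section 2.3]{LWZ4}. The condition $q(Z)=0$ serves there only to give all
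holomorphic fields potentials and lifts. Fields in $\operatorname{Lie}R$ have
these by definition. We recall the steps to make this visible.

Work with potentials invariant under the torus generated by
$\operatorname{Im}Y$. On them the Lichnerowicz operator of each $\omega_i$ is
real, and its complex kernel consists of the potentials of
$\operatorname{Lie}R$. This gives the first assertion
\cite[Lemma 4.4]{LWZ3}.

Put $\mu=\omega_0^2$ and $\mathcal F(u)=\int u\,\mu-\mathcal E(u)$, where
$\mathcal E$ is the Monge--Amp\`ere energy. By the Cartan decomposition of
$R$, the functional $\mathcal F$ is proper on each orbit $R\cdot\omega_i$.
Move $\omega_i$ to a minimum point, with potential $u_i$. There $d\mathcal F$
annihilates the kernel of the Lichnerowicz operator. So there is a smooth
invariant $v_i$ such that $d(\mathcal M_Y+s\mathcal F)=O(s^2)$ at $u_i+sv_i$,
where $\mathcal M_Y$ is the modified K-energy.

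Lemmas 2.6--2.8 of \cite{LWZ3} hold for any K\"ahler class on any compact
orbifold with isolated singularities. They give a weak geodesic between these
two potentials, along which $\mathcal M_Y$ is convex. They also show that the
slope of $\mathcal F$ increases along it by at least a fixed multiple of the
squared $L^2(\mu)$ distance of the endpoints modulo constants. That squared
distance is therefore $O(s)$. Letting $s\to0$ shows that $u_1-u_0$ is
constant.
\end{proof}

\section{Energy and pluricanonical forms}\label{sec:energy}

\subsection{No loss of Calabi energy}

\begin{proposition}\label{noloss}
Every geometric limit satisfies $\Ca(\omega_Z)=\lim_{t\to\infty}\Ca(t)$.
Moreover, for each $\epsilon>0$ there is $A$ such that
$\int_{\{|S|>A\}}S^2\,dV_t\leq\epsilon$ for all $t$.
\end{proposition}

\begin{proof}
The energy decreases to a limit $\Ca_\infty$, and
$\Ca(\omega_Z)\leq\Ca_\infty$ by Fatou's lemma. Fix $T>0$, and put
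$d_j=d_2(\varphi(t_j),\varphi(t_j+T))$. Chen's inequality
\cite{Chen}, \cite[Corollary 1.2]{BB} gives
\begin{equation}\label{chen}
T\Ca_\infty\leq\mathcal M(\varphi(t_j))-\mathcal M(\varphi(t_j+T))
\leq\Ca(t_j)^{1/2}d_j.
\end{equation}
Since $d_j\leq T\Ca(0)^{1/2}$, Lemma~\ref{pot}(c) bounds
$u_j=\varphi(t_j+T)-\varphi(t_j)$ uniformly. On $Z^\circ$ these functions
converge to
\begin{equation}\label{uT}
u^T=\int_0^TF_\tau^*(S_Z-\bar S)\,d\tau=T(S_Z-\bar S)+O(T^2).
\end{equation}

We estimate $d_j$ by the length of the affine segment. The volume form of
$(1-s)\omega(t_j)+s\omega(t_j+T)$ has mass $V$. It converges on $Z^\circ$ to
the volume form $dV^s$ of $(1-s)\omega_Z+sF_T^*\omega_Z$, which also has mass
$V$. Thus none of this mass concentrates at $\Sigma$. As $u_j$ is bounded,
\[
\limsup_jd_j\leq\int_0^1\Bigl(\int_Z(u^T)^2dV^s\Bigr)^{1/2}ds
=T\,\Ca(\omega_Z)^{1/2}+O(T^2).
\]
Insert this in \eqref{chen}, divide by $T$, and let $T\to0$. We obtain
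$\Ca_\infty\leq\Ca(\omega_Z)$.

It follows that
$\int_{M\setminus\Phi_j(Q)}S^2\to\int_{Z\setminus Q}S_Z^2$ for every compact
domain $Q\subset Z^\circ$. On $\Phi_j(Q)$ the scalar curvature is bounded. A
sequence violating the last assertion would contradict these two facts.
\end{proof}

\subsection{Nonnegative Kodaira dimension}

In this subsection $\kappa(M)\geq0$. Fix $0\neq\sigma\in H^0(M,K_M^m)$.

\begin{proposition}\label{oscbound}
The oscillation of $\varphi(t)$ is bounded independently of $t$.
\end{proposition}

\begin{proof}
Put $w_t=\frac1m\log|\sigma|^2_{\omega(t)}$. The measure $e^{w_t}dV_t$ does
not depend on $t$, and $\Delta w_t\geq S$ by the Poincar\'e--Lelong formula.
The measure $\Delta w_t$ has total mass zero, so
$\|\Delta w_t\|_1\leq2\|S\|_1\leq C$. Lemma~\ref{pot}(b) gives
\begin{equation}\label{wL1}
\|w_t-\bar w_t\|_1\leq C.
\end{equation}

For $\delta>0$, the function $f=(|\sigma|^2+\delta)^{1/(2m)}$ satisfies
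$\Delta f\geq-\frac12|S|f$. By Proposition~\ref{noloss},
\[
\|\nabla f\|_2^2\leq\int|S|f^2\,dV_t\leq A\|f\|_2^2+\epsilon^{1/2}\|f\|_4^2.
\]
Choose $\epsilon$ with $C_S\epsilon^{1/2}\leq\frac12$, apply \eqref{sob}, and
let $\delta\to0$. This gives $\|e^{w_t}\|_2\leq C\|e^{w_t}\|_1$, where
$\|e^{w_t}\|_1$ is a fixed positive number. By Cauchy--Schwarz, $w_t\geq-C$ on
a set of volume at least $C^{-1}$. Now \eqref{wL1} yields $\bar w_t\geq-C$.
Hence the entropy is bounded:
\[
\int_M\log\frac{dV_t}{dV_0}\,dV_t=\int_M(w_0-w_t)\,dV_t\leq C.
\]

Put $\psi_t=\varphi(t)-\sup\varphi(t)$. By Tian's estimate \cite{Tian}, there
is $\gamma>0$ with $\int e^{-\gamma\psi_t}dV_0\leq C$. Jensen's inequality and
the entropy bound give $\int(-\psi_t)\,dV_t\leq C$. Since
$\Delta(-\psi_t)\geq-2$ in the metric $\omega(t)$, Lemma~\ref{pot}(a) bounds
$\sup(-\psi_t)$.
\end{proof}

\begin{proposition}\label{rigid}
For every geometric limit there is a biholomorphism $f:M\to Z$ such that
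$f^*\omega_Z$ is a smooth cscK metric in $2\pi\Omega$.
\end{proposition}

\begin{proof}
\textit{Step 1: equicontinuity.}
Let $\phi:\mathbb D\to M$ range over discs of a fixed size in complex lines of
a fixed finite atlas. Lengths and areas refer to $\omega(t_j)$. By
Proposition~\ref{oscbound}, $\phi^*\omega(t_j)$ has a uniformly bounded
potential. Jensen's formula bounds the area of $\phi(\mathbb D_r)$ by
$C/|\log r|$ for $r\leq\frac12$. By the length--area inequality, there is
$s\in(r/2,r)$ such that the loop $\phi(\partial\mathbb D_s)$ has squared
length at most $C/|\log r|$.

Fix $\eta>0$, take $r$ small, and suppose that $\phi(\mathbb D_s)$ has
diameter at least $\eta$. The distance to the loop then takes every value in
$[0,\eta/3]$ on the closed disc. This distance is $1$-Lipschitz and $\Sigma$
is finite. So for large $j$ the disc contains a point $x$ at distance at least
$\eta'$ from the loop, with $d(\pi_j(x),\Sigma)\geq\eta'$. Here $\eta'>0$
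depends only on $\eta$ and $\#\Sigma$. A ball of definite size about $x$ has
bounded geometry, by Theorem~\ref{compact}. Lelong's monotonicity formula
bounds the area of the disc from below by a constant $c(\eta)>0$. For small
$r$ this is a contradiction.

The maps $\pi_j:(M,\omega(0))\to Z$ are thus asymptotically equicontinuous. A
subsequence converges uniformly to a continuous surjection $f:M\to Z$.

\textit{Step 2: the map is holomorphic.}
On compact subsets of $U=f^{-1}(Z^\circ)$, the maps $\Phi_j^{-1}$ are defined
for large $j$ and converge uniformly to $f$. They are holomorphic for complex
structures converging smoothly to $J_Z$. Hence they converge smoothly,
$f|_U$ is holomorphic, and $\omega(t_j)\to f^*\omega_Z$ on $U$.

Let $g$ be holomorphic near a point of $\Sigma$ and vanish there. Then
$g\circ f$ is continuous, and holomorphic off its zero set. By Rad\'o's
theorem it is holomorphic. So $f$ is holomorphic, and $M\setminus U$ is a
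proper analytic subset.

\textit{Step 3: the map is an isomorphism.}
A subsequence of $\psi_{t_j}$ converges in $L^1$ to a bounded
$\omega(0)$-plurisubharmonic function $\psi$. The positive currents
$\omega(0)+\ddc\psi$ and $f^*\omega_Z$ agree on $U$. Both have bounded local
potentials, so neither charges $M\setminus U$. They are therefore equal, and
$f^*[\omega_Z]=2\pi\Omega$.

It follows that $f$ contracts no curve. Its degree is one because the volumes
agree. Since $Z$ is normal, $f$ is an isomorphism. Each local group is the
fundamental group of the link of a smooth point, so it is trivial. Thus
$f^*\omega_Z$ is smooth.

Finally, $\osc u^T$ in \eqref{uT} is bounded independently of $T$, by
Proposition~\ref{oscbound}. The maximum and minimum points of $S_Z$ are fixed
by $F_\tau$, so $\osc u^T\geq T\osc S_Z$. Hence $S_Z$ is constant.
\end{proof}

Cohomologous cscK metrics on $M$ differ by an automorphism \cite{BB}. This
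proves parts (1)--(3) of Theorem~\ref{main} when $\kappa(M)\geq0$.

For part (6), choose $r$ with $L^r$ very ample, and write
$h(t)=h(0)e^{-\varphi(t)}$, where $h(0)$ has curvature $\omega(0)$. Recall
that $\rho_{r,t}(x)=\sup_s|s(x)|^2/\|s\|_2^2$. The upper bound is
Lemma~\ref{pot}(a) applied to $|s|^2$. The lower bound follows from
$\|s\|_2^2\leq V\sup|s|^2$ and Proposition~\ref{oscbound}, by comparison with
time zero.

\begin{proof}[Proof of Corollary~\ref{cor}]
If \eqref{sob} holds, apply Proposition~\ref{rigid}. If a cscK metric exists,
the K-energy is bounded below \cite{BB}, so $\Ca(t)\to0$. By
\cite[Theorem 1.5]{LW}, in a cscK class on a surface all metrics of
sufficiently small Calabi energy have uniformly bounded Sobolev constants.
\end{proof}

\section{Polarization and Bergman estimates}\label{sec:pol}

In this section and the next, $\kappa(M)=-\infty$. Then $p_g(M)=0$, so $M$ is
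projective, $H^2(M,\R)=H^{1,1}(M,\R)$, and $b^+(M)=1$. The formula
\[
|x|^2=\frac{2(x\cdot\Omega)^2}{\Omega^2}-x^2
\]
defines a Euclidean norm on $H^2(M,\R)$, with $|x\cdot y|\leq|x||y|$. Let $W$
be the smallest rational subspace containing $\Omega$.

\subsection{The cohomology of a limit}

Fix a geometric limit, and put $\Omega_Z=[\omega_Z]/2\pi$. Let $Z_0$ be the
complement of small disjoint open balls about the points of $\Sigma$. Its
boundary is a union of rational homology spheres. So, with real coefficients,
$H^1(Z)=H^1(Z_0)$ and $H^2(Z)=H^2(Z_0)=H^2(Z_0,\partial Z_0)$. Extension by
zero along $\Phi_j$ defines
\[
e_j:H^2(Z,\R)\longrightarrow H^2(M,\R).
\]
This map preserves intersection forms, and its adjoint is $\Phi_j^*$. Since
$D$ annihilates $H^2(\partial Z_0,\Z)$, the map $De_j$ sends integral classes
on $Z_0$ to integral classes on $M$.

\begin{lemma}[Invariance of the numerical data]\label{topology}
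After passing to a subsequence, $e_j=e$ is independent of $j$. Its adjoint
$e^*$ satisfies $e^*K_M=K_Z$, $e^*\Omega=\Omega_Z$, and $ee^*=\mathrm{id}$ on
$W$. Moreover $p_g(Z)=0$ and $q(Z)=q(M)$. In particular,
$\chi(\OO_Z)=\chi(\OO_M)$.
\end{lemma}

\begin{proof}
The existence of $e_j$ gives $2p_g(Z)+1=b^+(Z)\leq b^+(M)=1$. So $p_g(Z)=0$.

Convergence of the K\"ahler forms gives $\Phi_j^*\Omega\to\Omega_Z$. For a
fixed class $\beta$, both $(e_j\beta)^2=\beta^2$ and
$e_j\beta\cdot\Omega=\beta\cdot\Phi_j^*\Omega$ are bounded. Thus $|e_j\beta|$
is bounded. The maps $De_j$ are bounded and integral, so they take only
finitely many values. Pass to a subsequence with $e_j=e$. Then
$e^*\Omega=\Omega_Z$.

The class $\nu=\Omega-e\Omega_Z$ is orthogonal to the image of $e$. Hence
\[
\nu\cdot\Omega=\nu^2=\Omega^2-\Omega_Z^2=0,
\]
by equality of volumes. So $|\nu|=0$, that is, $\Omega=e\Omega_Z$. The image
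of $e$ is a rational subspace containing $\Omega$, so it contains $W$, and
$ee^*$ is the projection onto it. The identity $e^*K_M=K_Z$ holds because
$\Phi_j^*J$ and $J_Z$ are homotopic on $Z_0$.

The map $\Phi_j^*:H^1(M,\R)\to H^1(Z_0,\R)$ is surjective by Mayer--Vietoris,
since $H^1(\partial Z_0,\R)=0$. If $\gamma$ lies in its kernel, then for every
$\gamma'\in H^1(M,\R)$,
\[
(\gamma\cup\gamma')\cdot\Omega=(\gamma\cup\gamma')\cdot e\Omega_Z
=\Phi_j^*(\gamma\cup\gamma')\cdot\Omega_Z=0.
\]
The hard Lefschetz theorem gives $\gamma=0$. Thus $b_1(Z)=b_1(M)$, and Hodge
theory gives $q(Z)=q(M)$.
\end{proof}

Since $p_g(Z)=0$, the orbifold $Z$ has a rational K\"ahler class. It is
projective by Baily's theorem \cite{Baily}.

\begin{lemma}[Uniform ampleness]\label{ample}
There is $\epsilon=\epsilon(M,\Omega,D)>0$ such that $e^*\beta$ is ample on
every geometric limit, for all rational $\beta\in W$ with
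$|\beta-\Omega|<\epsilon$.
\end{lemma}

\begin{proof}
For small $\epsilon$ we have $(e^*\beta)^2=\beta^2>0$. By Nakai's criterion,
it suffices to exclude an irreducible curve $C\subset Z$ with
$e^*\beta\cdot C\leq0$. For such a curve, $c=e[C]$ lies in the lattice
$D^{-1}H^2(M,\Z)$, and $0<c\cdot\Omega\leq\epsilon|c|$. Adjunction gives
$(K_Z+C)\cdot C\geq-2$, so $-c^2\leq2+|K_M||c|$. If
$\epsilon^2\leq\Omega^2/4$, we obtain
\[
|c|^2\leq\tfrac12|c|^2+2+|K_M||c|.
\]
Thus $c$ belongs to a finite set depending only on $M,\Omega,D$. For small
$\epsilon$, no element of this set satisfies
$0<c\cdot\Omega\leq\epsilon|c|$.
\end{proof}

\subsection{Complete section spaces}

We give each line bundle on $M$ the Hermitian metric whose curvature is
$\omega(t)$-harmonic. This metric is unique up to a constant factor. For
bundles as in \eqref{decomp}, denote the metrics by $h_i(t)$ and their
curvatures by $\theta_i(t)$. Then $\omega(t)=\sum\alpha_i\theta_i(t)$. The
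trace of $\theta_i(t)$ is a constant independent of $t$, so
Lemma~\ref{pot}(a) gives
\begin{equation}\label{moser}
\sup_M|s|^2_{h_i(t)}\leq C\|s\|_{2}^2\qquad\text{for }s\in H^0(M,L_i).
\end{equation}
An \emph{orthonormal embedding} $\iota_t:M\to\PP$ is one defined by
$L^2$-orthonormal bases at time $t$.

\begin{proposition}\label{embed}
There are very ample bundles $L_i$ satisfying \eqref{decomp}, chosen in terms
of $M,\Omega,D$ only, with the following property. Along a subsequence of any
geometrically convergent sequence, the bundles $(L_i,h_i(t_j))$ converge on
$Z^\circ$ to very ample line bundles $L_{i,Z}$ on $Z$ with harmonic curvature.
Any given orthonormal bases subconverge smoothly on $Z^\circ$ to orthonormal
bases of the whole spaces $H^0(Z,L_{i,Z})$. For the resulting embedding
$\iota_Z$, we have $[\iota_{t_j}(M)]\to[\iota_Z(Z)]$ in the Hilbert scheme.

If $\Omega=c_1(L)$, one can take $p=1$ and $L_1$ a power of $L$.
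\end{proposition}

\begin{proof}
Choose a basis of $W$ consisting of rational ample classes within distance
$\epsilon$ of $\Omega$, whose open cone contains $\Omega$. Take line bundles
$L_i^0$ representing positive multiples of these classes. If $\Omega=c_1(L)$,
take $L_1^0=L$.

The harmonic curvature of $L_i^0$ has $L^2$ norm determined by cohomology. It
therefore subconverges smoothly on $Z^\circ$ to an $L^2$ harmonic form. This
form extends over the centre of each uniformizing ball. Indeed, a cutoff at
radius $\delta$ has gradient of $L^2$ norm $O(\delta)$, so the form is weakly
closed and coclosed on the whole ball.

As in \cite[Lemma 3.1]{LWZ3}, convergence of the curvatures gives convergence
of the unitary connections in suitable gauges. A punctured uniformizing ball
is simply connected, so the limit connection extends over it together with its
curvature. We obtain an orbifold holomorphic line bundle of class
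$e^*c_1(L_i^0)$. Its $D$th power descends to $Z$, and is ample by
Lemma~\ref{ample}.

Quotient singularities are rational, so a line bundle $B$ on $Z$ satisfies
\[
\chi(Z,B)=\tfrac12B\cdot(B-K_Z)+\chi(\OO_Z).
\]
By Lemma~\ref{topology}, every tensor product of the descended bundles has the
same Euler characteristic as the corresponding bundle on $M$.

Now apply Matsusaka's theorem \cite[Theorem 2.4]{Mat}. For ample bundles with
a fixed Hilbert polynomial on normal projective varieties with rational
singularities, it gives one integer $m$ such that the $m$th power is very
ample and its positive powers have no higher cohomology. Take one $m$ for all
$i$, and put $L_i=(L_i^0)^{Dm}$. Then $h^0(M,L_i)=h^0(Z,L_{i,Z})$.

By \eqref{moser}, orthonormal bases subconverge on $Z^\circ$, and they lose no
$L^2$ mass outside large compact sets. The limits extend over $\Sigma$ by
Hartogs' theorem. They are orthonormal, hence bases by the dimension count. In
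particular $\iota_{t_j}\Phi_j\to\iota_Z$ on $Z^\circ$. Any Hilbert limit thus
contains the reduced scheme $\iota_Z(Z)$. The two schemes have the same
Hilbert polynomial, so they coincide.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(6) when $\kappa(M)=-\infty$]
Write $L_1=L^r$. The upper bound is \eqref{moser}. For the lower bound we use
the transfer theorem \cite[Theorem 3.5]{LWZ3}. It states that $\rho_r$ is
bounded below along any sequence of polarized surfaces converging smoothly,
off a finite set, to a polarized orbifold, provided that orthonormal bases of
$L^r$ converge to a complete orthonormal basis of a very ample bundle. By
Proposition~\ref{embed}, every sequence $t_j\to\infty$ has such a subsequence.
On bounded time intervals, use continuity and the very ampleness of $L^r$.
\end{proof}

\section{Test configurations and convergence}\label{sec:conv}

Fix the bundles of Proposition~\ref{embed} and a reference embedding $\iota$.
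After rescaling the metrics $h_i(t)$, we write $\iota_t=A(t)\iota$ with
$A(t)\in G$. The matrix $A(t)$ is determined up to left multiplication by $K$.

\subsection{The finite-dimensional dynamics}

\begin{lemma}\label{window}
In the setting of Proposition~\ref{embed}, there is a unique Hermitian
$C_Z\in\operatorname{Lie}G$ with $\iota_ZF_\tau=e^{\tau C_Z}\iota_Z$. For each
$\tau$, the matrices $B_j=A(t_j+\tau)A(t_j)^{-1}$ satisfy
$B_j^*B_j\to e^{2\tau C_Z}$. Moreover,
\begin{equation}\label{CZ}
-\DF_Z(C_Z)=\|C_Z\|_Z^2=\frac{\Ca(\omega_Z)}{16\pi^2}.
\end{equation}
\end{lemma}

\begin{proof}
The Killing field $J\nabla S_Z$ lifts to each $L_{i,Z}$. Its flow preserves
the harmonic curvature, so it changes the Hermitian metric only by a constant
factor. The trace-free part of its action on sections is therefore
skew-Hermitian. Complexifying gives $C_Z$. It is unique because $Z$ is
irreducible and its image in each factor is nondegenerate. As
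$f_{C_Z}=S_Z-\bar S$, formula \eqref{futaki} gives \eqref{CZ}.

Apply Proposition~\ref{embed} at the times $t_j+\tau$, with the same maps
$\Phi_j$. Along a subsequence, $\iota_{t_j+\tau}\Phi_j$ converges to an
orthonormal embedding $\iota'$ of $(Z,F_\tau^*\omega_Z)$. For each $i$, choose
$N_i+1$ points of $Z^\circ$ whose images in $\PP^{N_i-1}$ under both $\iota_Z$
and $\iota'$ are in general position. A projective transformation depends
continuously on a projective frame and its image. So $B_j$ subconverges to
some $B\in G$ with $\iota'=B\iota_Z$.

In particular, the two embeddings use the same line bundles. The map
$\iota_ZF_\tau$ is also an orthonormal embedding for $F_\tau^*\omega_Z$ and
these bundles. Hence $B\in Ke^{\tau C_Z}$, and $B^*B=e^{2\tau C_Z}$ for every
subsequential limit $B$.
\end{proof}

\begin{lemma}\label{spectrum}
All the matrices $C_Z$ are $K$-conjugate to one diagonal matrix $\Lambda$,
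with decreasing entries in each factor. These entries lie in
$\mathbb F=\Q(\alpha_1,\dots,\alpha_p)$.
\end{lemma}

\begin{proof}
Consider the real span of the cocharacters of $T_{C_Z}$. On it, $\DF_Z$ is a
linear form and $\|\cdot\|_Z^2$ is a quadratic form. In a basis of
cocharacters, both have coefficients in $\mathbb F$. By \eqref{futaki}, the
quadratic form is positive definite and
$\DF_Z(\xi)=-\langle\xi,C_Z\rangle_Z$. So the coordinates of $C_Z$, and hence
its eigenvalues, lie in $\mathbb F$. This is the argument of Futaki--Mabuchi
\cite{FM}.

The ordered singular values of $A(t+1)A(t)^{-1}$ in each factor depend
continuously on $t$. By Lemma~\ref{window}, they form a bounded curve whose
cluster values are spectra of matrices $e^{C_Z}$. The cluster set is connected
and countable, so it is a point.
\end{proof}

Let $G_\Lambda$ and $K_\Lambda$ be the centralizers of $\Lambda$ in $G$ and
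$K$. Both are connected. The next lemma is the linear algebra of
\cite[Section 2]{CSW}. We give a short proof for the product group $G$.

\begin{lemma}[The Hilbert limit set]\label{limitset}
The orthonormal bases at integer times can be chosen so that
$B_n=A(n+1)A(n)^{-1}\to e^\Lambda$ and, for large $n$,
\begin{equation}\label{factor}
R_nA(n)=P_nC_0,\qquad R_n\to1,\qquad P_n\in G_\Lambda,\qquad C_0\in G.
\end{equation}
Put $[\overline M]=\lim_{s\to\infty}e^{s\Lambda}C_0[M]$. The cluster set of
$A(n)[M]$ is connected and lies in $\overline{G_\Lambda[\overline M]}$. Each
of its points is an embedded geometric limit with $C_Z=\Lambda$.
\end{lemma}

\begin{proof}
First choose the bases recursively so that each $B_n$ is positive Hermitian.
Along a convergent subsequence, Lemma~\ref{window} with $\tau=1,2$ gives
$B_n^2\to e^{2C_Z}$ and $B_nB_{n+1}^2B_n\to e^{4C_Z}$. So both $B_n$ and
$B_{n+1}$ tend to $e^{C_Z}$. It follows that $B_{n+1}-B_n\to0$ along the whole
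sequence, and that $B_n$ approaches the $K$-conjugacy class of $e^\Lambda$.
Lifting through the bundle $K\to K/K_\Lambda$, we find $k_n\in K$ with
$k_n^{-1}B_nk_n\to e^\Lambda$ and $k_{n+1}^{-1}k_n\to1$. Replace $A(n)$ by
$k_n^{-1}A(n)$. Now $B_n\to e^\Lambda$.

Let $\mathfrak m$ be the space of matrices, in each factor, whose diagonal
blocks for the eigenspaces of $\Lambda$ vanish. We solve
\[
\operatorname{pr}_{\mathfrak m}\bigl((1+X_{n+1})B_n(1+X_n)^{-1}\bigr)=0
\]
in the Banach space $c_0(\Z,\mathfrak m)$, after replacing $B_n$ by
$e^\Lambda$ for $n<n_0$. At $X=0$ and $B_n\equiv e^\Lambda$, the linearization
acts on each entry by $x\mapsto(e^{\lambda'}x_{n+1}-e^\lambda x_n)_n$, where
$\lambda\neq\lambda'$ are eigenvalues of $\Lambda$. This operator is
invertible because the shift is an isometry. For large $n_0$, the implicit
function theorem gives a solution. Rescale $1+X_n$ to an element $R_n\to1$ of
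$G$, and put $C_0=R_{n_0}A(n_0)$. This gives \eqref{factor}, with
$P_{n+1}P_n^{-1}\to e^\Lambda$.

Decompose a vector of $E$ representing $C_0[M]$ into $\Lambda$-eigenvectors
$v_\lambda$. Each nonzero component satisfies
$|P_nv_\lambda|=e^{\lambda n+o(n)}$. The top component represents
$[\overline M]$. So $A(n)[M]$ and $P_n[\overline M]$ have the same cluster
points.

By Proposition~\ref{embed} and Lemma~\ref{window}, these points are geometric
limits with $C_Z=\Lambda$. They are fixed by $e^\Lambda$. Since
$B_n\to e^\Lambda$, the distance between consecutive points $A(n)[M]$ tends to
zero. The cluster set is therefore connected.
\end{proof}

\subsection{Uniqueness of the flow limit}

\begin{lemma}\label{isometry}
Let $Z_1,Z_2\subset\PP$ be orthonormally embedded geometric limits, of
possibly different flows, with $C_{Z_1}=C_{Z_2}=\Lambda$. The stabilizer of
$[Z_1]$ in $G_\Lambda$ is reductive. If $[Z_2]\in G_\Lambda[Z_1]$, then some
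element of $K_\Lambda$ maps $Z_1$ isometrically onto $Z_2$.
\end{lemma}

\begin{proof}
The Lie algebra of the stabilizer consists of the holomorphic fields that lift
to all $L_{i,Z_1}$ and commute with the extremal field. This is
$\operatorname{Lie}R$ in Theorem~\ref{fixed}, so the stabilizer is reductive.

Suppose that $[Z_2]=g[Z_1]$ with $g\in G_\Lambda$. The isomorphism
$g:Z_1\to Z_2$ lifts to the orbifold charts, because the local groups are the
local fundamental groups. It preserves the bundles $L_{i,Z}$, hence the
K\"ahler classes, and it intertwines the extremal fields.
Theorem~\ref{fixed} gives $a$ in the stabilizer such that $ga$ is an isometry.
Then $ga$ preserves the harmonic curvature forms, so it multiplies each $L^2$
inner product by a constant. Its determinants are one, so $ga\in K_\Lambda$.
\end{proof}

We use the orbit lemma \cite[Lemma 4.8]{LWZ3}, which is adapted from
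\cite{CSW}. Let $\mathscr C$ be a nonempty compact connected
$K_\Lambda$-invariant subset of a $G_\Lambda$-orbit closure in $\PP(E)$.
Suppose that every $x\in\mathscr C$ has reductive stabilizer and satisfies
$\mathscr C\cap G_\Lambda x=K_\Lambda x$. The lemma states that $\mathscr C$
is then a single $K_\Lambda$-orbit.

By Lemmas~\ref{limitset} and \ref{isometry}, this applies to the union of the
$K_\Lambda$-orbits of the cluster points of $A(n)[M]$. Lemma~\ref{isometry}
now shows that all limits at integer times are holomorphically isometric, by
maps preserving the bundles $L_{i,Z}$. For a general sequence, write
$t_j=n_j+\tau_j$ with $\tau_j\to\tau\in[0,1]$. The limit is then
$(Z,F_\tau^*\omega_Z)$, where $(Z,\omega_Z)$ is a limit along $n_j$. This
proves uniqueness for one flow.

\subsection{Independence of the initial metric}

Let $\omega'(t)$ be a second flow in $2\pi\Omega$ satisfying \eqref{sob}.
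Choose $D$, the bundles $L_i$ and the reference embedding to serve both flows.
Primes refer to the second flow.

\begin{lemma}\label{twoflows}
The matrices $A'(t)A(t)^{-1}$ remain in a compact subset of $G$.
\end{lemma}

\begin{proof}
Take both potentials relative to the same background metric. The Calabi flow
does not increase $d_2$ \cite{CC,BDL}. By Lemma~\ref{pot}(c),
$\varphi'(t)-\varphi(t)$ is uniformly bounded.

It suffices to argue along a sequence $t_j\to\infty$ on which
Proposition~\ref{embed} applies to both flows. Write $h_i'=h_ie^{-v_i}$. The
function $v=\sum\alpha_iv_i$ differs from $\varphi'-\varphi$ by a constant, so
$\osc v\leq C$. Rescale $h_i'$ so that $\|s\|\leq\|s\|'$ on $H^0(M,L_i)$, with
equality for some $s_i$ of norm one. We must prove that $\|s\|'\leq C\|s\|$.

Put $Q=\Phi_j'(Z_0')$. Apply \eqref{moser} for the first flow to a
$\|\cdot\|'$-orthonormal basis and sum. This gives $e^{v_i}\rho_i'\leq C$,
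where $\rho_i'$ is the Bergman function of $h_i'$. On $Q$ we have
$\rho_i'\geq C^{-1}$ by Proposition~\ref{embed}. Hence $v_i\leq C$ on $Q$.

For the second flow, \eqref{moser} gives $e^{-v_i}|s_i|_{h_i}^2\leq C$. The
$s_i$ subconverge to nonzero sections on $Z$. So there is a point where
$|s_i|_{h_i}\geq C^{-1}$ for every $i$. At that point $v\geq-C$, and therefore
$v\geq-C$ everywhere.

As all $\alpha_i$ are positive, these two bounds give $v_i\geq-C$ on $Q$.
Convergence of the bases for the second flow now yields
\[
\|s\|'^{\,2}\leq C\sup_Q|s|_{h_i'}^2\leq C\sup_M|s|_{h_i}^2\leq C\|s\|^2.
\qedhere
\]
\end{proof}

Choose bases for both flows as in Lemma~\ref{limitset}, and put
$g_n=A'(n)A(n)^{-1}$. Along a subsequence, $g_n\to g$ and both flows converge.
For each $k\in\Z$ we then have $g_{n+k}\to e^{k\Lambda'}ge^{-k\Lambda}$. These
limits are bounded independently of $k$, which forces $\Lambda'g=g\Lambda$.
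Both matrices are diagonal and ordered, so $\Lambda'=\Lambda$ and
$g\in G_\Lambda$. Since $[Z']=g[Z]$, Lemma~\ref{isometry} completes the proof
of part (1) of Theorem~\ref{main}.

The first degenerations also agree. Put $c=C_0'C_0^{-1}$. The matrices
$P_n'cP_n^{-1}=R_n'g_nR_n^{-1}$ are bounded. A nonzero block of $c$ from the
$\lambda$-eigenspace to the $\lambda'$-eigenspace would grow in these matrices
like $e^{(\lambda'-\lambda)n+o(n)}$. So the blocks with $\lambda'>\lambda$
vanish, and $c$ preserves the weight filtrations of $\Lambda$. The
degenerations $(C_0\iota,\Lambda)$ and $(C_0'\iota,\Lambda)$ are therefore the
same.

\subsection{The optimal degeneration}

Consider the degeneration $(C_0\iota,\Lambda)$, with central fibre
$\overline M$. The point $[Z]$ lies in the closure of
$G_\Lambda[\overline M]$. Normality is open in flat families, so $\overline M$
is normal.

The torus $T_\Lambda$ is central in $G_\Lambda$. This orbit closure is thus a
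connected family of $T_\Lambda$-invariant subschemes, and the invariants of
$\Lambda$ on $\overline M$ and on $Z$ agree. By \eqref{CZ},
\[
-\DF(\Lambda)=\|\Lambda\|^2=\frac{\Ca(\omega_Z)}{16\pi^2}.
\]
If $\omega_Z$ is cscK, then $\Lambda=0$. Otherwise \eqref{don} and
Proposition~\ref{noloss} give
\[
\Ca(\omega_Z)^{1/2}=\frac{-4\pi\DF(\Lambda)}{\|\Lambda\|}
\leq\sup_\xi\frac{-4\pi\DF(\xi)}{\|\xi\|}
\leq\inf_\omega\Ca(\omega)^{1/2}
\leq\lim_{t\to\infty}\Ca(t)^{1/2}=\Ca(\omega_Z)^{1/2}.
\]
This proves \eqref{opt} and part (2). For rational $\Omega$ we have
$\mathbb F=\Q$, so a positive multiple of $\Lambda$ is integral.

A point of an orbit closure with reductive stabilizer is the limit of a point
of the orbit under a one-parameter subgroup \cite[Proposition 1]{Don12}. By
Lemma~\ref{isometry}, there are therefore $g\in G_\Lambda$ and an integral
$\eta\in\operatorname{Lie}G_\Lambda$ with
\[
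\lim_{s\to\infty}e^{s\eta}g[\overline M]=[Z].
\]
This is the second degeneration, and part (4) is proved.

\subsection{Stability and existence}

If $\Lambda\neq0$, choose a cocharacter $\Lambda_1$ of $T_\Lambda$ whose
direction is close to that of $\Lambda$. It has the same central fibre
$\overline M$, and $\DF_Z(\Lambda_1)<0$. If $\Lambda=0$, put $\Lambda_1=0$.

As in \cite[Lemma 4.5]{LWZ3}, decompose $E$ under the commuting elements
$\Lambda_1$ and $\eta$. For a large integer $m$, the element $m\Lambda_1+\eta$
selects the lexicographically highest nonzero component. It therefore
degenerates $gC_0[M]$ to $[Z]$. All fibres of this test configuration are
normal, so its total space is normal. Its invariant is
\[
m\DF_Z(\Lambda_1)+\DF_Z(\eta).
\]
For $\Lambda\neq0$ and $m$ large, this is negative. If $\omega_Z$ is cscK,
conjugate $\eta$ in the reductive stabilizer so that its circle acts
isometrically. Then \eqref{futaki} shows that the invariant is zero.

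K-semistability thus forces $\omega_Z$ to be cscK. K-polystability makes the
configuration a product, so $(Z,\Omega_Z)\cong(M,\Omega)$. The local groups
are then trivial, and $\omega_Z$ is smooth.

Finally, an extremal metric in $2\pi\Omega$ moves under the flow by
automorphisms. Its flow satisfies \eqref{sob} and has that metric as its
limit. By part (1), so does every flow satisfying \eqref{sob}. This completes
the proof of Theorem~\ref{main}.\qed

\section{An example of a singular limit}\label{sec:ex}

Let $X$ be the blow-up of $\PP^1\times\PP^1$ at $(\infty,\infty)$, which is
the del Pezzo surface of degree seven. Its automorphisms preserve the affine
chart $\C^2$, and $\operatorname{Aut}^0(X)=\operatorname{Aff}(1)^2$. Let $M$
be the blow-up of $X$ at $q_1=(0,0)$ and $q_2=(1,1)$. This is the del Pezzo
surface of degree five. We prove Theorem~\ref{example} for
\[
\Omega_\epsilon=c_1(X)-\epsilon(E_1+E_2),\qquad
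\epsilon=1/n,\quad n\text{ a large integer}.
\]
The idea is that the optimal degeneration makes the two points collide.

\subsection{A flow with bounded Sobolev constants}

The anticanonical polygon of $X$ is $P=\{|x|\leq1,\ |y|\leq1,\ x+y\leq1\}$. It
satisfies
\[
|P|=\tfrac72,\qquad \int_Px=\int_Py=-\tfrac13,\qquad
\int_Px^2=\int_Py^2=\tfrac{13}{12},\qquad \int_Pxy=-\tfrac5{24}.
\]
Let $m=(m_1,m_2)$ generate the flow $(e^{-sm_1}z_1,e^{-sm_2}z_2)$. Up to a
constant, its weight function on $P$ is $\ell=-(m_1x+m_2y)$. Since $P$ is
reflexive, $\int_{\partial P}\ell=3\int_P\ell$ for the lattice boundary
measure. Hence
\[
\DF_X(m)=-\frac12\int_P\ell=-\frac{m_1+m_2}6,\qquad
\|m\|_X^2=\frac{265(m_1^2+m_2^2)-121\,m_1m_2}{252}.
\]
The ratio $\Psi(m)=-\DF_X(m)/\|m\|_X$ is a positive multiple of the cosine of
the angle between $m$ and $(1,1)$ in this norm. Thus
\begin{equation}\label{gap}
\max\Psi=\Psi(1,1)=\sqrt{\tfrac{28}{409}},\qquad
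\Psi(m)\leq\Psi(1,0)=\sqrt{\tfrac7{265}}\quad\text{if }\min(m_1,m_2)\leq0.
\end{equation}

The class $2\pi c_1(X)$ contains a toric extremal metric $\omega_X$
\cite{CLW,He}. By \eqref{futaki}, its energy is
$16\pi^2\cdot\frac{28}{409}=8\pi^2\cdot\frac{56}{409}$.

We glue in Burns metrics, as in \cite{AP}. Near each $q_i$, choose coordinates
with $\omega_X=\ddc(|z|^2+\phi)$ and $\phi=O(|z|^4)$. With a fixed cutoff
$\chi$ at each point, set
\[
\omega_\epsilon=\omega_X+\epsilon\,\ddc(\chi\log|z|^2)\in2\pi\Omega_\epsilon.
\]
Near $E_i$ this form is the scalar-flat Burns metric
$\ddc(|z|^2+\epsilon\log|z|^2)$ plus $\ddc\phi$. Put
$\varrho^2=|z|^2+\epsilon$. In the Burns metric, the curvature is
$O(\varrho^{-2})$, and $|\nabla^l\ddc\phi|=O(\varrho^{2-l})$ for $l\leq2$. So
on a small fixed neighbourhood of $E_i$, the form $\omega_\epsilon$ is
K\"ahler with uniformly bounded scalar curvature. Away from the $E_i$ it
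converges smoothly to $\omega_X$. Therefore
$\Ca(\omega_\epsilon)\to8\pi^2\cdot\frac{56}{409}$.

By \cite[Corollary 1.3]{LWZ1}, as recorded in \cite[Section 6]{LWZ3}, a flow
is global and satisfies \eqref{sob} if $c_1(M)\cdot\Omega>0$ and
\[
\Ca(\omega(0))<8\pi^2\Bigl(c_1(M)^2
-\frac{2(c_1(M)\cdot\Omega)^2}{3\Omega^2}\Bigr).
\]
Here $c_1(M)\cdot\Omega_\epsilon=7-2\epsilon$ and
$\Omega_\epsilon^2=7-2\epsilon^2$. The bracket tends to
$\frac13>\frac{56}{409}$. So for small $\epsilon$ the flow from
$\omega_\epsilon$ satisfies \eqref{sob}. Let $Z$ be its limit.

\subsection{The limit is singular}

We need a rough form of Stoppa's expansion for blow-ups \cite{Stoppa}. Let $I$
be the ideal of two distinct fixed points of an integral $m\neq0$.
Alternatively, let $m=(1,1)$ and $I=(z_1-z_2,z_1^2)$. Polarize
$\operatorname{Bl}_IX$ by $c_1(X)$ minus $\epsilon$ times the exceptional
divisor, and suppose that this class is ample.

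For large divisible $k$, its space of sections is the kernel of the surjection
\[
H^0(K_X^{-k})\longrightarrow H^0(K_X^{-k}\otimes\OO/I^l),\qquad l=\epsilon k.
\]
We have $I^r/I^{r+1}=\operatorname{Sym}^r(I/I^2)$. So the traces of $1,m,m^2$
on the target are polynomials in $(k,l)$ of degrees at most $2,3,4$, which
vanish at $l=0$. Their coefficients are $O(1)$, $O(|m|)$ and $O(|m|^2)$
respectively. It follows that
\begin{equation}\label{expand}
\frac{-\DF_{\operatorname{Bl}_IX}(m)}{\|m\|_{\operatorname{Bl}_IX}}
=\Psi(m)+O(\epsilon),
\end{equation}
uniformly in $m$ and $I$.

Blow up $X\times\C$ along the curve defined by $(z_1-z_2,\,z_1(z_1-w))$, where
$w$ is the coordinate on $\C$. This is a flat family of complete
intersections, so the blow-up commutes with restriction to the fibres. For
small $\epsilon$ we obtain an ample test configuration for
$(M,\Omega_\epsilon)$, with $m=(1,1)$ and central ideal $(z_1-z_2,z_1^2)$. By
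\eqref{don}, \eqref{expand} and part (2) of Theorem~\ref{main},
\begin{equation}\label{lower}
\frac{\Ca(\omega_Z)^{1/2}}{4\pi}\geq\sqrt{\tfrac{28}{409}}-O(\epsilon)>0.
\end{equation}

Suppose that $Z$ is smooth. Then $\overline M$ is smooth, since smoothness is
open in flat families. A multiple of $\Lambda$ thus gives an optimal test
configuration that is smooth over $\C$.

The curves $E_1,E_2$ specialize to effective divisors of degree $\epsilon$ on
$\overline M$. The class $n\Omega_\epsilon$ is integral, so every curve on
$\overline M$ has degree at least $\epsilon$. These two divisors are therefore
reduced and irreducible. Their intersection numbers show that they are
disjoint $(-1)$-curves.

Contract them in the family. We obtain a smooth test configuration for $X$.
The anticanonical class of its central fibre is the push-forward of the ample
class $\Omega_\epsilon$, and so is ample. The central fibre is thus a del
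Pezzo surface of degree seven, that is, $X$ itself. A test configuration whose
polarized central fibre is isomorphic to the general fibre is a product. After
conjugation in $\operatorname{Aut}^0(X)$, ours is generated by some
$m\in\Z^2$, and $m\neq0$ by \eqref{lower}.

The two contracted divisors give disjoint sections of this product. They are
orbit closures of two points of the chart $\C^2$. If $m_1,m_2>0$, both points
would tend to the origin. Hence $\min(m_1,m_2)\leq0$. Since $\overline M$ is
the blow-up of $X$ at the two limit points, \eqref{opt}, \eqref{expand} and
\eqref{gap} give
\[
\frac{\Ca(\omega_Z)^{1/2}}{4\pi}\leq\sqrt{\tfrac7{265}}+O(\epsilon).
\]
For small $\epsilon$ this contradicts \eqref{lower}. So $Z$ is singular. By
part (1) of Theorem~\ref{main}, it is the limit of every flow in
$2\pi\Omega_\epsilon$ satisfying \eqref{sob}. This proves
Theorem~\ref{example}.\qed

\begin{thebibliography}{99}\small
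\bibitem{AP} C. Arezzo and F. Pacard, Blowing up and desingularizing constant
scalar curvature K\"ahler manifolds, Acta Math. 196 (2006).
\bibitem{Baily} W. L. Baily, On the imbedding of V-manifolds in projective
space, Amer. J. Math. 79 (1957).
\bibitem{BB} R. Berman and B. Berndtsson, Convexity of the K-energy on the
space of K\"ahler metrics and uniqueness of extremal metrics, J. Amer. Math.
Soc. 30 (2017).
\bibitem{BDL} R. Berman, T. Darvas and C. H. Lu, Convexity of the extended
K-energy and the large time behavior of the weak Calabi flow, Geom. Topol. 21
(2017).
\bibitem{CC} E. Calabi and X. X. Chen, The space of K\"ahler metrics II,
J. Differential Geom. 61 (2002).
\bibitem{Chen} X. X. Chen, Space of K\"ahler metrics III, Invent. Math. 175
(2009).
\bibitem{CLW} X. X. Chen, C. LeBrun and B. Weber, On conformally K\"ahler,
Einstein manifolds, J. Amer. Math. Soc. 21 (2008).
\bibitem{CSW} X. X. Chen, S. Sun and B. Wang, K\"ahler--Ricci flow,
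K\"ahler--Einstein metric, and K-stability, Geom. Topol. 22 (2018).
\bibitem{Darvas} T. Darvas, The Mabuchi geometry of finite energy classes,
Adv. Math. 285 (2015).
\bibitem{DR} R. Dervan and J. Ross, K-stability for K\"ahler manifolds, Math.
Res. Lett. 24 (2017).
\bibitem{Don05} S. K. Donaldson, Lower bounds on the Calabi functional,
J. Differential Geom. 70 (2005).
\bibitem{Don12} S. K. Donaldson, Stability, birational transformations and the
K\"ahler--Einstein problem, Surv. Differ. Geom. 17 (2012).
\bibitem{FM} A. Futaki and T. Mabuchi, Bilinear forms and extremal K\"ahler
vector fields associated with K\"ahler classes, Math. Ann. 301 (1995).
\bibitem{He} W. He, Remarks on the existence of bilaterally symmetric extremal
K\"ahler metrics on $\mathbb{CP}^2\sharp2\overline{\mathbb{CP}^2}$,
arXiv:0705.4111.
\bibitem{His} T. Hisamoto, Lower bound of the Calabi functional and
non-Archimedean K-energy, arXiv:2611.11938.
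\bibitem{LS} C. LeBrun and S. Simanca, Extremal K\"ahler metrics and complex
deformation theory, Geom. Funct. Anal. 4 (1994).
\bibitem{LW} H. Li and B. Wang, Calabi-energy sublevels, K-stability and
Calabi flow, arXiv:2611.14189.
\bibitem{LWZ1} H. Li, B. Wang and K. Zheng, Long-time existence of the Calabi
flow on K\"ahler surfaces with bounded Sobolev constants, arXiv:2610.05217.
\bibitem{LWZ2} H. Li, B. Wang and K. Zheng, second paper of their series, on
weak compactness of the Calabi flow (2026); quoted here from
\cite[Theorem 2.1]{LWZ3}.
\bibitem{LWZ3} H. Li, B. Wang and K. Zheng, Calabi flow on polarized K\"ahler
surfaces, arXiv preprint, November 2026.
\bibitem{LWZ4} H. Li, B. Wang and K. Zheng, Calabi flow in the controlled
K\"ahler cone, arXiv:2611.19934.
\bibitem{Mat} T. Matsusaka, On polarized normal varieties I, Nagoya Math. J.
104 (1986).
\bibitem{Ross} J. Ross, Unstable products of smooth curves, Invent. Math. 165
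(2006).
\bibitem{SD} Z. Sj\"ostr\"om Dyrefelt, K-semistability of cscK manifolds with
transcendental cohomology class, J. Geom. Anal. 28 (2018).
\bibitem{Stoppa} J. Stoppa, Unstable blowups, J. Algebraic Geom. 19 (2010).
\bibitem{Sz} G. Sz\'ekelyhidi, The Calabi functional on a ruled surface, Ann.
Sci. \'Ec. Norm. Sup\'er. 42 (2009).
\bibitem{Tian} G. Tian, On K\"ahler--Einstein metrics on certain K\"ahler
manifolds with $C_1(M)>0$, Invent. Math. 89 (1987).
\bibitem{Xia} M. Xia, On sharp lower bounds for Calabi-type functionals and
destabilizing properties of gradient flows, Anal. PDE 14 (2021).
\bibitem{ZZ} J. Zhang and K. Zhou, On the geometry of non-collapsed polarized
cscK surfaces, arXiv:2606.02816.
\end{thebibliography}
\end{document}
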